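\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{op}[thm]{Open Problem}
\numberwithin{equation}{section}

\title{Burst of a viscous drop in an extensional Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a drop with surface tension and viscosity ratio $\lambda$ in a three-dimensional Stokes fluid. The fluid is driven at infinity by a straining flow with a single direction of fastest stretching, for instance uniaxial or planar extension. We prove, for every $\lambda\in(0,\infty)$, that a nearly spherical drop bursts when the capillary number $\Ca$ is large: either its boundary becomes singular in finite time, or its length grows exponentially for all time, at the rate of the imposed flow. The same growth holds for every continuation past singularities which obeys the energy inequality. For $\lambda=1$ the threshold is explicit and the initial shape is arbitrary. We also prove that, for $\lambda\le 1$, there is no smooth convex axisymmetric steady drop in uniaxial extension when $\Ca>C\lambda^{-1/6}$. This is the exponent predicted by Taylor in 1964.
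\end{abstract}

\tableofcontents

\section{Introduction}

Emulsions and polymer blends are produced by exposing drops of one liquid to the straining motion of another. The basic fact of the subject goes back to the experiments of Taylor \cite{T34}. In a weak extensional flow a drop settles to a steady shape. In a strong one it \emph{bursts}: it reaches no equilibrium and is drawn into an ever longer thread, which may then break. The outcome depends on the capillary number $\Ca$, which compares viscous and capillary stresses, and on the ratio $\lambda$ of the viscosity of the drop to that of the ambient fluid. Taylor \cite{T64} later predicted, by a slender-body argument, that steady drops disappear when $\Ca$ is of order $\lambda^{-1/6}$, as $\lambda\to0$.

These statements rest on experiments, formal expansions and numerical computations. To our knowledge it has not been proved, for any $\lambda$, that a three-dimensional drop must burst at large $\Ca$. One difficulty is that surface tension is not a small perturbation for large times. Its effect grows as the thread thins, and it is expected to cause Rayleigh--Plateau instabilities and pinch-off. One therefore cannot hope to follow the interface for all time.

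We obtain two results, which are stated precisely in Section \ref{sec-main} for the system described in Section \ref{sec-setting}. Roughly, in units where the stretching rate and the initial radius are $1$, they read
\begin{align*}
\Ca\ge \Ca_*(\lambda)\quad&\Longrightarrow\quad \diam\Omega(t)\ge c\,e^{t}\ \text{ for all large } t,\\
\Ca> C\lambda^{-1/6},\ \lambda\le1\quad&\Longrightarrow\quad\text{there is no convex axisymmetric steady drop.}
\end{align*}
In the first one, $\Omega(t)$ is the region occupied by an initially spherical drop, and no symmetry or regularity is assumed for large times. The second one concerns uniaxial extension.

Both proofs use the energy balance modulated by the imposed flow. The main observation behind the first is that the capillary energy grows too slowly to pay for stopping the elongation, whatever the shape of the drop. The second relies on a convexity identity and on a trace inequality for thin bodies. The strategy is explained in Section \ref{sec-strategy}, earlier work is discussed in Section \ref{sec-lit}, and what remains open is listed in Section \ref{sec-op}.

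\section{Setting of the problem}\label{sec-setting}

\subsection{Imposed flow and units}
The imposed velocity is $Ex$, with $E\neq0$ symmetric and trace-free. We choose the axes and the unit of time so that
\[
E=\diag(e_1,e_2,e_3),\qquad 1=e_1\ge e_2\ge e_3,\qquad\text{and we set}\quad \beta:=-e_3=1+e_2 .
\]
Thus $e_2\in[-\frac12,1]$. Uniaxial, planar and biaxial extension correspond to $e_2=-\frac12$, $0$ and $1$. The other units are such that the drop has volume $4\pi/3$ and the ambient fluid has viscosity $1$. The drop then has viscosity $\lambda>0$, and the surface tension coefficient is
\[
\gamma=1/\Ca .
\]

\subsection{The two-phase Stokes system}
Let $\Omega$ be the bounded open set occupied by the drop and $\Gamma=\partial\Omega$. We write $n$ for the outer normal, $H=\dv_\Gamma n$, and $|\Gamma|$ for the area. Let $\mu=\lambda$ in $\Omega$ and $\mu=1$ outside, and let $D(u)$ be the symmetric gradient. The velocity $u$ is continuous and solves
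\[
\dv\big(2\mu D(u)-p\,\mathrm{Id}\big)=0,\quad \dv u=0\quad\text{in }\R^3\setminus\Gamma,\qquad [\![2\mu D(u)-p\,\mathrm{Id}]\!]\,n=\gamma Hn\quad\text{on }\Gamma,
\]
where the jump is the outer minus the inner value. The perturbation $w=u-Ex$ belongs to
\[
\V:=\{w\in L^6(\R^3)^3:\ \nabla w\in L^2,\ \dv w=0\}.
\]
Equivalently, $w$ is the unique element of $\V$ such that
\begin{equation}\label{weak}
2\int_{\R^3}\mu\, D(w):D(\varphi)=2(1-\lambda)\int_\Omega E:D(\varphi)-\gamma\int_\Gamma H\,n\cdot\varphi\qquad\text{for all }\varphi\in\V .
\end{equation}
We recall that for $w\in\V$,
\begin{equation}\label{korn}
\int_{\R^3}\nabla w:\nabla w^T=0,\qquad\text{hence}\qquad 2\int_{\R^3}|D(w)|^2=\int_{\R^3}|\nabla w|^2 .
\end{equation}

A \emph{classical solution} is a family $\Omega(t)$ whose boundaries are $C^1$ in time, are of Sobolev class $H^8$ locally uniformly in time, and move with normal velocity $u\cdot n$. A \emph{steady drop} is a set $\Omega$ with smooth boundary such that $u\cdot n=0$ on $\Gamma$.

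\subsection{The modulated energy balance}
Set $\D:=2\int\mu|D(w)|^2$. Take $\varphi=w$ in \eqref{weak} and use $\int_\Gamma Hn\cdot Ex=\int_\Gamma\dv_\Gamma(Ex)=-\int_\Gamma n\cdot En$. This gives
\begin{equation}\label{energy}
\gamma\int_\Gamma H\,u\cdot n+\D=-\gamma\int_\Gamma n\cdot En+2(1-\lambda)\int_\Omega E:D(w).
\end{equation}
For a classical solution the first term is $\gamma\frac{d}{dt}|\Gamma|$. Note also that $-n\cdot En\le\beta$.

\subsection{Generalized solutions}
Singularities may form, so we also consider a much larger class, in which only the transport of the drop and an energy inequality are retained.

\begin{defn}\label{def-gen}
Let $\Omega_0$ be a bounded open set of volume $4\pi/3$ with $C^2$ boundary $\Gamma_0$. A \emph{generalized solution} on $[t_0,\infty)$ starting from $\Omega_0$ consists of sets $\Omega(t)$ of volume $4\pi/3$, with jointly measurable indicator function and $\Omega(t_0)=\Omega_0$, a field $w\in L^2_{\rm loc}([t_0,\infty);\V)$, and a function $0\le\mathcal A\in L^1_{\rm loc}([t_0,\infty))$, with the following two properties. For all $t\ge t_0$ and all $\phi\in C_c^1([t_0,\infty)\times\R^3)$,
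\begin{equation}\label{transport}
\int_{\Omega(t)}\phi(t)-\int_{\Omega_0}\phi(t_0)=\int_{t_0}^t\int_{\Omega(s)}\big(\partial_t\phi+(Ex+w)\cdot\nabla\phi\big).
\end{equation}
For almost all $t\geq t_0$,
\begin{equation}\label{ineq}
\gamma\mathcal A(t)+\int_{t_0}^t\D\le\gamma|\Gamma_0|+\int_{t_0}^t\Big(\beta\gamma\mathcal A+2(1-\lambda)\int_{\Omega(s)}E:D(w)\Big)ds .
\end{equation}
\end{defn}

By \eqref{energy}, a global classical solution is a generalized solution with $\mathcal A=|\Gamma|$. The definition is designed to cover varifold solutions in the spirit of \cite{Abels}, for which $\mathcal A$ is the mass of the varifold. The existence of such continuations is neither used nor proved here.

\section{Main results}\label{sec-main}

\subsection{A few notations}
We measure the length of the drop in the stretching direction by
\[
L(\Omega):=\inf_{c\in\R}\|x_1-c\|_{L^6(\Omega)}\le|\Omega|^{1/6}\diam\Omega .
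\]
For the unit ball, $L=(4\pi/63)^{1/6}$. Given $\rho:\Sph\to(0,\infty)$, we write $\Omega_\rho=\{ry: y\in\Sph,\ 0\le r<\rho(y)\}$. We set
\[
\lambda_-:=\min(1,\lambda),\qquad\kappa:=|1-\lambda|\,|E|\Big(\frac{8\pi}{3\lambda}\Big)^{1/2},\qquad C_S^2:=\frac13\Big(\frac2\pi\Big)^{4/3}.
\]
The last constant is that of the Sobolev inequality $\|f\|_{L^6(\R^3)}\le C_S\|\nabla f\|_{L^2(\R^3)}$, see \cite{Talenti}.

\subsection{Burst at large capillary number}

\begin{thm}\label{thm-burst}
Let $\lambda>0$ and $e_2<1$. There are $\Ca_*,\delta_*,T>0$, depending only on $\lambda$ and $e_2$, with the following property. Let $\Ca\ge\Ca_*$, and let $\Omega_{\rho_0}$ have volume $4\pi/3$, with $\|\rho_0-1\|_{H^8(\Sph)}\le\delta_*$. Then there is a unique classical solution on $[0,T]$ starting from $\Omega_{\rho_0}$. Every generalized solution on $[T,\infty)$ starting from $\Omega(T)$ satisfies
\[
L(\Omega(t))\ge e^{t-T}\qquad\text{for all }t\ge T,
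\]
and $e^{-t}L(\Omega(t))$ converges to a positive finite limit.
\end{thm}

In particular the classical solution either breaks down in finite time or elongates exponentially for ever. It never approaches a steady or periodic state. The large time part of the theorem comes from the following criterion, which holds for all shapes and all capillary numbers.

\begin{prop}\label{prop-escape}
Let $\lambda>0$ and $e_2<1$. Consider a generalized solution on $[0,\infty)$ starting from $\Omega_0$, and set
\[
L_c:=\frac{C_S}{\sqrt{\lambda_-(1-e_2)}}\Big(\sqrt{\gamma|\Gamma_0|}+\frac{\kappa}{\sqrt\beta}\Big).
\]
Then $e^{-t}L(\Omega(t))$ has a limit as $t\to\infty$, and
\[
\big|e^{-t}L(\Omega(t))-L(\Omega_0)\big|\le L_c\qquad\text{for all }t\ge0 .
\]
\end{prop}

For $\lambda=1$ we have $\kappa=0$. Since $4\pi C_S^2(4\pi/63)^{-1/3}<4$, we obtain an explicit threshold.

\begin{cor}\label{cor}
Let $\lambda=1$ and $e_2<1$. If $\Ca>C_S^2|\Gamma_0|/\big((1-e_2)L(\Omega_0)^2\big)$, then $e^{-t}L(\Omega(t))$ has a positive limit for every generalized solution starting from $\Omega_0$. For the unit ball this holds when $\Ca\ge8/3$ in uniaxial extension, and when $\Ca\ge4$ in planar extension.
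\end{cor}

\subsection{Taylor's bound for steady drops}
Let $\Omega$ be convex. By John's theorem \cite{John}, the ellipsoid $\mathcal E\subset\Omega$ of largest volume is unique, and $\Omega$ lies in the ellipsoid obtained by dilating $\mathcal E$ by the factor $3$ about its center. We denote the semi-axes of $\mathcal E$ by $b_1\ge b_2\ge b_3$. They describe the length, width and thickness of the drop.

\begin{thm}\label{thm-steady}
Let $0<\lambda\le1$ and $e_2\ne0$. There is $C$, depending only on $e_2$, such that every convex steady drop satisfies
\begin{equation}\label{sizes}
b_3\le \frac{C}{\Ca},\qquad b_1\le\frac{C}{\Ca\sqrt\lambda},\qquad \Ca\le C\lambda^{-1/3}.
\end{equation}
If $e_2=-\frac12$ and the drop is a body of revolution about the $x_1$-axis, then moreover
\begin{equation}\label{taylor}
b_2\le\frac{C}{\Ca},\qquad b_1\ge\frac{\Ca^2}{C},\qquad \Ca\le C\lambda^{-1/6}.
\end{equation}
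\end{thm}

Let us comment on these results. The bounds \eqref{taylor} have the orders of magnitude of the formal theory \cite{T64,AL}. That theory gives a convex drop with parabolic profile, of radius of order $\Ca^{-1}$ and length of order $\Ca^2$, which exists up to $\Ca\approx0.148\,\lambda^{-1/6}$. Theorem \ref{thm-steady} assumes neither slenderness nor a particular profile. It does assume convexity, and it does not assert that steady drops exist up to this order. Theorem \ref{thm-burst} makes no geometric assumption along the evolution, but our threshold $\Ca_*$ is not explicit in general.

\subsection{Strategy of the proofs}\label{sec-strategy}
The mechanism of Proposition \ref{prop-escape} can be seen on the scalar inequalities
\[
\gamma \mathcal A'+W^2\le\beta\gamma\mathcal A+K,\qquad L'\ge L-W,
\]
where $W$ stands for the size of $w$ and $K$ is a constant.
\begin{itemize}
\item The first inequality shows that $W$ grows at most like $e^{\beta t/2}$, in the mean square sense.
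\item The second one shows that $W$ would have to be of size $e^t$ to stop a long drop. This is impossible if $\beta<2$, which is exactly the condition $e_2<1$.
\item When $\lambda\ne1$, the constant $K$ is not small and the drop must first become long. For $\gamma=0$ a ball is deformed into longer and longer ellipsoids. We show that this motion is stable on bounded time intervals as $\gamma\to0$.
\end{itemize}
For a steady drop, the difficulty is that the last term in \eqref{energy} is not small and could balance the dissipation alone. Convexity allows us to absorb it, with constants independent of the shape and of $\lambda\le1$. It then remains to bound from below the dissipation caused by the return flow inside a thin drop.

\subsection{Organization of the proofs}
Proposition \ref{prop-escape} is proved in Section \ref{sec-escape}. The ellipsoidal motion is studied in Section \ref{sec-ell}. Its stability is established in Section \ref{sec-limit}, which ends with the proof of Theorem \ref{thm-burst}. Section \ref{sec-steady}, on Theorem \ref{thm-steady}, can be read independently.

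\subsection{Comparison with the literature}\label{sec-lit}
Critical capillary numbers were measured by Taylor \cite{T34} and by Bentley and Leal \cite{BL}. They were estimated through small deformation expansions by Barth\`es-Biesel and Acrivos \cite{BA}, and computed by Rallison and Acrivos \cite{RA}. For $\lambda=1$ in uniaxial extension the computed value is about $0.12$, so the constants in Corollary \ref{cor} are far from optimal. The slender-body theory of \cite{T64} was developed by Buckmaster \cite{Buck}, Acrivos and Lo \cite{AL}, Hinch and Acrivos \cite{HA}, and Howell and Siegel \cite{HS}. Stone and Leal \cite{SL} studied the role of the initial elongation, which also enters Proposition \ref{prop-escape}. We refer to \cite{Stone} for a review. All these works are experimental, formal or numerical.

The rigorous theory known to us concerns local well-posedness and the stability of equilibria. See G\"unther and Prokert \cite{GP} for the one-phase problem, Pr\"uss and Simonett \cite{PS} for two phases, and \cite{MP,BM} for planar interfaces.

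We use three known tools. The ellipsoidal motion for $\gamma=0$ comes from Eshelby's theorem \cite{Eshelby} and was studied by Bilby, Eshelby and Kundu \cite{BEK}. The quasilinearization through rotation invariance in Section \ref{sec-limit} is due to G\"unther and Prokert \cite{GP,Prokert}. The integration by parts in Lemma \ref{lem-convex} is a variant of a classical one for convex domains, see \cite[Section 3.1.1]{Grisvard}.

\subsection{Some open problems}\label{sec-op}
\begin{op}
We expect that Theorem \ref{thm-burst} holds with $\Ca_*=C\lambda^{-1/6}$ for small $\lambda$. We also leave open whether the thread pinches off in finite time.
\end{op}
\begin{op}
Optimality of the exponent in \eqref{taylor} would require the construction of slender steady drops, including their tips.
\end{op}
\begin{op}
In biaxial extension one has $\beta=2$, and our argument is borderline. Simple shear, where the stretching is only linear in time, is not covered either.
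\end{op}

\section{Escape of long drops}\label{sec-escape}

\begin{proof}[Proof of Proposition \ref{prop-escape}]
\emph{Step 1: A weighted bound on the dissipation.} For any $\theta\in(0,1)$, the Cauchy--Schwarz inequality gives
\[
\Big|2(1-\lambda)\int_{\Omega}E:D(w)\Big|\le\kappa\,\D^{1/2}\le\theta\D+\frac{\kappa^2}{4\theta}.
\]
With $P(t)=\gamma\int_0^t\mathcal A$, inequality \eqref{ineq} therefore yields, for almost all $t$,
\[
P'-\beta P+(1-\theta)\int_0^t\D\le\gamma|\Gamma_0|+\frac{\kappa^2t}{4\theta}.
\]
We multiply by $\beta e^{-\beta t}$ and integrate over $(0,\tau)$. The first two terms give $\beta e^{-\beta\tau}P(\tau)\ge0$. Letting $\tau\to\infty$ and using Fubini's theorem, we find
\[
(1-\theta)Y^2\le\gamma|\Gamma_0|+\frac{q^2}{4\theta},\qquad\text{where}\quad Y^2:=\int_0^\infty e^{-\beta t}\D\,dt,\quad q:=\frac\kappa{\sqrt\beta}.
\]
Thus $Y$ is finite. If $0<q<Y$, the choice $\theta=q/(2Y)$ gives $Y^2\le\gamma|\Gamma_0|+qY$. If $q=0$ we let $\theta\to0$. In all cases $Y\le\sqrt{\gamma|\Gamma_0|}+q$.

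By \eqref{korn}, $\lambda_-\|\nabla w\|_{L^2}^2\le\D$. Since $2-\beta=1-e_2>0$, we deduce
\begin{equation}\label{integrable}
\int_0^\infty e^{-t}\|w_1\|_{L^6}\,dt\le\frac{C_S}{\sqrt{\lambda_-}}\,Y\Big(\int_0^\infty e^{-(2-\beta)t}dt\Big)^{1/2}\le L_c .
\end{equation}

\emph{Step 2: Transport of the length.} Fix $c\in\R$ and $M>0$. Set $g=e^{-t}x_1-c$ and $g_M=M\tanh(g/M)$. Then
\[
\partial_tg_M+Ex\cdot\nabla g_M=0,\qquad |w\cdot\nabla g_M|\le e^{-t}|w_1| .
\]
We use $\phi=g_M^6\,\zeta(x/R)$ in \eqref{transport}, where $\zeta\in C_c^\infty(\R^3)$ equals $1$ on the unit ball. The term containing $\nabla\zeta$ is bounded by
\[
C_M\int_0^t\Big(|\Omega(s)\setminus B_R|+R^{-1}\|w\|_{L^6}\Big)ds,
\]
which tends to $0$ as $R\to\infty$. Hence $y_M(t):=\|g_M(t)\|_{L^6(\Omega(t))}>0$ is locally absolutely continuous, and H\"older's inequality gives $|(y_M^6)'|\le6e^{-t}y_M^5\|w_1\|_{L^6}$. It follows that, for $0\le s\le t$,
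\[
|y_M(t)-y_M(s)|\le\int_s^te^{-\tau}\|w_1\|_{L^6}\,d\tau .
\]
We let $M\to\infty$ by monotone convergence and then take the infimum over $c$. This shows that $|e^{-t}L(\Omega(t))-e^{-s}L(\Omega(s))|$ obeys the same bound. We conclude with \eqref{integrable}.
\end{proof}

\section{The motion without surface tension}\label{sec-ell}

We use Eshelby's theorem \cite{Eshelby} in its incompressible form. Let $\Omega$ be an ellipsoid and $M$ a symmetric trace-free matrix. Let $v_M\in\V$ solve
\[
\int_{\R^3}D(v_M):D(\varphi)=\int_\Omega M:D(\varphi)\qquad\text{for all }\varphi\in\V .
\]
Then $v_M$ is affine in $\Omega$, and its gradient there depends smoothly on the semi-axes.

\begin{lem}\label{lem-ell}
Let $\gamma=0$, $\lambda>0$ and $e_2<1$. There is a global classical solution starting from the unit ball which consists of centered ellipsoids $\Omega_*(t)$. Their semi-axes $a_i(t)$ lie along the coordinate axes and are smooth in $t$, and $a_1(t)\to\infty$.
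\end{lem}

\begin{proof}
\emph{Step 1: The equation for the semi-axes.} Define $\mathbb T M:=D(v_M)|_\Omega$. Then $|\Omega|\,\mathbb TM:M'=\int D(v_M):D(v_{M'})$. In particular $\mathbb T$ is symmetric and $|\mathbb TM|^2\le\mathbb TM:M$, so that $0\le\mathbb T\le\mathrm{Id}$. Thus the spectrum of $\mathrm{Id}+(\lambda-1)\mathbb T$ lies between $1$ and $\lambda$, and we may set
\[
G:=\big(\mathrm{Id}+(\lambda-1)\mathbb T\big)^{-1}E .
\]
Since $G=E+(1-\lambda)\mathbb TG$, the field $w=(1-\lambda)v_G$ solves \eqref{weak} with $\gamma=0$, and $D(u)=G$ in $\Omega$.

Suppose that $\Omega$ is centered and aligned with the axes. By reflection symmetry, $\mathbb T$ preserves diagonal matrices and $u=Gx$ in $\Omega$, with $G=\diag(G_1,G_2,G_3)$. We therefore obtain a solution by solving $a_i'=G_ia_i$ with $a_i(0)=1$. It is global because $|G|\le|E|/\lambda_-$, and it satisfies $a_1a_2a_3=1$.

\emph{Step 2: Elongation.} We have
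\begin{equation}\label{lyap}
\frac d{dt}\sum_ie_i\log a_i=G:E\ge\frac{|E|^2}{\max(1,\lambda)} .
\end{equation}
Suppose that $a_1=a_j$ at some time, with $j\in\{2,3\}$. Then $\mathbb T$ commutes with the exchange of $x_1$ and $x_j$. The diagonal matrices which are odd under this exchange form a line, which is thus an eigendirection of $\mathbb T$. It follows that $G_1-G_j$ is a positive multiple of $e_1-e_j>0$. Hence $\log(a_1/a_j)$ has a positive derivative whenever it vanishes, and $a_1\ge a_j$ for all $t\ge0$. Since $a_1a_2a_3=1$, this gives $|\log a_j|\le2\log a_1$. By \eqref{lyap}, $a_1\to\infty$.
\end{proof}

\section{The limit of vanishing surface tension}\label{sec-limit}

Write $\Omega_*(t)=\Omega_{\rho_*(t)}$, so that $\rho_*$ is smooth on $[0,\infty)\times\Sph$. In this section $T$, $\lambda$ and $E$ are fixed, constants may depend on them, and $\gamma\in[0,1]$. We abbreviate $H^s=H^s(\Sph)$.

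\begin{prop}\label{prop-limit}
There are $\delta_0,C>0$ such that, if $\|\rho_0-1\|_{H^8}+\gamma\le\delta_0$, then there is a unique classical solution $\Omega_{\rho(t)}$ on $[0,T]$ starting from $\Omega_{\rho_0}$. It satisfies
\[
\sup_{t\in[0,T]}\|\rho(t)-\rho_*(t)\|_{H^8}\le C\big(\|\rho_0-1\|_{H^8}+\gamma\big).
\]
\end{prop}

\subsection{Reformulation on the sphere}
Given $\rho$ and a vector field $g:\Sph\to\R^3$, let $w\in\V$ solve
\[
2\int_{\R^3}\mu D(w):D(\varphi)=\int_{\Sph}g(y)\cdot\varphi(\rho(y)y)\,dy\qquad\text{for all }\varphi\in\V,
\]
where $\mu$ is associated with $\Omega_\rho$. We set $(S(\rho)g)(y):=w(\rho(y)y)$. The operator $S(\rho)$ is symmetric and nonnegative on $L^2(\Sph)^3$.

Let $\nu=y-\nabla\rho/\rho$. On $\partial\Omega_\rho$ we have $n\,dS=\rho^2\nu\,dy$. The area is $\int_{\Sph}j(\rho,\nabla\rho)$, with $j(\rho,p)=\rho\sqrt{\rho^2+|p|^2}$. Its first variation gives
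\begin{equation}\label{curv}
\rho^2H=-\dv\partial_pj+\partial_\rho j .
\end{equation}
Since $\int_\Omega E:D(\varphi)=\int_\Gamma En\cdot\varphi$ and $y\cdot\nu=1$, the evolution equation is
\begin{equation}\label{evol}
\partial_t\rho=F_\gamma(\rho):=U\cdot\nu,\qquad U=U_0-\gamma U_1,
\end{equation}
where
\[
U_0=\rho Ey+2(1-\lambda)S(\rho)[\rho^2E\nu],\qquad U_1=S(\rho)[\rho^2H\nu].
\]
We denote by $B_s(t)$ the open ball of radius $\delta$ centered at $\rho_*(t)$ in $H^s$. Thus $B_8(t)\subset B_7(t)\subset B_4(t)$.

\begin{lem}\label{lem-S}
There is $\delta>0$ such that, for $s\in\{4,7,8\}$, $0\le k\le s-1$ and $t\in[0,T]$, the map $\rho\mapsto S(\rho)$ is smooth from $B_s(t)$ to $\mathcal L(H^k,H^{k+1})$. Each of its derivatives is bounded there, uniformly in $t$.
\end{lem}

\begin{proof}
Fix $t$, and let $\mu_*$ be the viscosity associated with $\Omega_*=\Omega_*(t)$. Let $\|\cdot\|_r$ denote the sum of the $H^r$ norms on $\Omega_*$ and on its exterior. Consider the transmission problem
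\begin{equation}\label{transm}
\int(2\mu_*D(v)-\pi\,\mathrm{Id}):\nabla\varphi=\int\Sigma:\nabla\varphi+\int_{\Sph}g\cdot\varphi(\rho_*y)\,dy,\qquad\dv v=f,
\end{equation}
for all $\varphi\in\dot H^1(\R^3)^3$, with $\Sigma$ and $f$ supported in a fixed ball. It has a unique solution $(v,\pi)\in\dot H^1\times L^2$. Since the interface is smooth, elliptic regularity (see \cite{ADN,PS}) gives
\[
\|(\nabla v,\pi)\|_r\le C\big(\|(\Sigma,f)\|_r+\|g\|_{H^{r-1/2}}\big)
\]
for $r=0$ and for integers $r\ge1$. By interpolation this also holds for $r=s-\frac12$.

Let $\Theta=\mathrm{id}+\mathrm{Ext}((\rho-\rho_*)y)$, where $\mathrm{Ext}:H^s\to H^{s+1/2}(\R^3)$ is a bounded linear extension from $\partial\Omega_*$ with values supported in a fixed ball. For small $\delta$, $\Theta$ is a diffeomorphism which maps $\Omega_*$ onto $\Omega_\rho$ and $\rho_*(y)y$ to $\rho(y)y$. Composing $w$ and its pressure with $\Theta$ gives a solution of \eqref{transm} with
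\[
(\Sigma,f)=\mathbb M(\nabla\Theta)(\nabla v,\pi).
\]
Here, on each side of the interface, $\mathbb M$ is an analytic matrix-valued function which vanishes at the identity.

The space $H^{s-1/2}(\R^3)$ is an algebra, and its elements are multipliers for $\|\cdot\|_0$ and $\|\cdot\|_{s-1/2}$. The Neumann series and the trace theorem therefore express $S(\rho)$ as a convergent power series in $\rho-\rho_*\in H^s$, both in $\mathcal L(H^{-1/2},H^{1/2})$ and in $\mathcal L(H^{s-1},H^s)$. We interpolate between these two spaces and decrease $\delta$ to bound the derivatives. All constants are uniform in $t\in[0,T]$ by compactness.
\end{proof}

Consequently, for $m\in\{7,8\}$, the maps $U_0$, $U_1$ and $F_\gamma$ are smooth from $B_m(t)$ to $H^m$, $H^{m-1}$ and $H^{m-1}$ respectively.

\subsection{Quasilinearization}
Let $Z_1,Z_2,Z_3$ be the generators of the rotations of $\Sph$, acting on vector fields as Lie derivatives. They commute with $\nabla$, $\dv$ and $\Delta$. We write $Z^\alpha$ for a product of $|\alpha|$ of them. Then $\sum_{|\alpha|\le m-1}\|Z^\alpha\rho\|_{H^1}$ is equivalent to $\|\rho\|_{H^m}$.

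Let $A:=\partial_p^2j(\rho,\nabla\rho)$, which is positive definite. Define $\mathcal N\eta:=\nu\cdot S(\rho)[\eta\nu]$ and
\[
\mathcal L_\gamma(\rho)\eta:=-\rho^{-1}U\cdot\nabla\eta+\gamma\,\mathcal N\dv(A\nabla\eta).
\]
By Lemma \ref{lem-S}, $\mathcal L_\gamma(\rho)\in\mathcal L(H^2,H^1)$ is a Lipschitz function of $(\gamma,\rho)\in[0,1]\times B_m(t)$.

\begin{lem}\label{lem-quasi}
Let $m\in\{7,8\}$ and $|\alpha|\le m-1$. For $\rho\in B_m(t)\cap H^{m+1}$,
\[
Z^\alpha F_\gamma(\rho)=\mathcal L_\gamma(\rho)Z^\alpha\rho+R_{\alpha,\gamma}(\rho),
\]
where $(\gamma,\rho)\mapsto R_{\alpha,\gamma}(\rho)$ is Lipschitz from $[0,1]\times B_m(t)$ to $H^1$, uniformly in $t$.
\end{lem}

\begin{proof}
We write $O(H^k)$ for a term which is a bounded Lipschitz function of $(\gamma,\rho)\in[0,1]\times B_m(t)$ with values in $H^k$. Set $g=\rho^2H\nu$, which is $O(H^{m-2})$.

\emph{Step 1: A commutator.} The operator $S$ is equivariant under rotations. Differentiating this property gives
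\[
Z_iS(\rho)g=S(\rho)Z_ig+S'(\rho)[Z_i\rho]\,g .
\]
The derivatives of $S$ on $B_4(t)$ are equivariant too. By induction, for $|\sigma|\le m-4$, the commutator $[Z^\sigma,S(\rho)]g$ is a sum of terms
\[
S^{(l)}(\rho)[Z^{\sigma_1}\rho,\dots,Z^{\sigma_l}\rho]\,Z^{\sigma_0}g,\qquad|\sigma_0|\le|\sigma|-1,\quad|\sigma_i|\le|\sigma| ,
\]
in which every $Z^{\sigma_i}\rho$ is $O(H^4)$.

Now write $Z^\alpha=Z^{\sigma'}Z^\sigma$, with $|\sigma|\le m-4$ and $|\sigma'|\le3\le m-4$. Then
\[
[Z^\alpha,S]g=Z^{\sigma'}[Z^\sigma,S]g+[Z^{\sigma'},S]Z^\sigma g .
\]
In the first commutator on the right, $Z^{\sigma_0}g$ is $O(H^3)$. By Lemma \ref{lem-S} with $(s,k)=(4,3)$, this commutator is $O(H^4)$, so the first term is $O(H^1)$. In the second term, $Z^\sigma g$ is $O(H^2)$ and receives at most two more derivatives. By Lemma \ref{lem-S} with $(s,k)=(4,0)$, this term is $O(H^1)$ as well.

\emph{Step 2: The principal terms.} By \eqref{curv} and the Leibniz rule,
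\[
Z^\alpha g=-\nu\dv(A\nabla Z^\alpha\rho)+O(L^2),\qquad Z^\alpha\nu=-\rho^{-1}\nabla Z^\alpha\rho+O(H^1).
\]
Indeed the remainders contain at most $m$, respectively $m-1$, derivatives of $\rho$. Together with Step 1, this yields
\[
\nu\cdot Z^\alpha U_1=-\mathcal N\dv(A\nabla Z^\alpha\rho)+O(H^1).
\]
Moreover $\nu\cdot Z^\alpha U_0=O(H^1)$. Finally, $U$ and $\nu$ are $O(H^{m-1})$. Hence in each mixed term of the Leibniz expansion of $Z^\alpha(U\cdot\nu)$, one factor is $O(H^1)$ and the other is $O(H^3)$. These terms are $O(H^1)$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem-diss}
For $\rho\in B_7(t)$, $\gamma,\eps\in[0,1]$ and $\eta\in H^2$,
\[
\int_{\Sph}\big(\mathcal L_\gamma(\rho)\eta+\eps\Delta\eta\big)\big(\eta-\dv(A\nabla\eta)\big)\le C\|\eta\|_{H^1}^2,
\]
with $C$ independent of $\gamma$ and $\eps$.
\end{lem}

\begin{proof}
The coefficients $A$ and $U/\rho$ are bounded in $C^1$, so the transport term is handled by integration by parts. Integrating by parts twice also shows that the term with $\eps$ is at most $\eps(C\|\eta\|_{H^1}^2-c\|\nabla^2\eta\|_{L^2}^2)$. For the capillary term, let $h=\dv(A\nabla\eta)$. The operator $\mathcal N$ is symmetric, nonnegative and bounded from $L^2$ to $H^1$. Therefore
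\[
\int(\mathcal Nh)(\eta-h)\le\int h\,\mathcal N\eta=-\int A\nabla\eta\cdot\nabla\mathcal N\eta\le C\|\eta\|^2_{H^1}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop-limit}}
\emph{Step 1: Regularization.} For $\eps\in(0,1)$ we solve
\[
\partial_t\rho=\eps\Delta\rho+F_\gamma(\rho),\qquad\rho(0)=\rho_0 .
\]
This is a semilinear heat equation whose nonlinearity is Lipschitz from $B_8(t)$ to $H^7$. It has a solution in $C_tH^8\cap L^2_tH^9\cap H^1_tH^7$, which continues as long as $v:=\rho-\rho_*$ satisfies $\|v\|_{H^8}\le\delta/2$. On this time interval $\partial_t\rho$ is bounded in $H^6$, so $\partial_tA$ is bounded, uniformly in $\gamma$ and $\eps$.

\emph{Step 2: Uniform estimate.} Recall that $\partial_t\rho_*=F_0(\rho_*)$. By Lemma \ref{lem-quasi} with $m=8$, for $|\alpha|\le7$,
\[
\partial_tZ^\alpha v=\big(\mathcal L_\gamma(\rho)+\eps\Delta\big)Z^\alpha v+r_\alpha,
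\]
where
\[
r_\alpha=\big(\mathcal L_\gamma(\rho)-\mathcal L_0(\rho_*)+\eps\Delta\big)Z^\alpha\rho_*+R_{\alpha,\gamma}(\rho)-R_{\alpha,0}(\rho_*).
\]
Since $\rho_*$ is smooth, $\|r_\alpha\|_{H^1}\le C(\|v\|_{H^8}+\gamma+\eps)$. Consider
\[
N(t):=\sum_{|\alpha|\le7}\int_{\Sph}\big(A\nabla Z^\alpha v\cdot\nabla Z^\alpha v+|Z^\alpha v|^2\big),
\]
which is equivalent to $\|v\|_{H^8}^2$. Lemma \ref{lem-diss} gives $N'\le C(N+\gamma^2+\eps^2)$. By Gronwall's inequality,
\[
\|v(t)\|_{H^8}\le C\big(\|\rho_0-1\|_{H^8}+\gamma+\eps\big).
\]
If $\delta_0$ and $\eps$ are small, the right-hand side is less than $\delta/4$. The solution then exists on $[0,T]$.

\emph{Step 3: Existence and uniqueness.} By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^7)$ as $\eps\to0$. The limit solves \eqref{evol} and satisfies the announced bound.

Let another classical solution agree with this one up to some time. For a short time afterwards it is a radial graph $\tilde\rho$, bounded in $H^8$, with $\tilde\rho(t)\in B_7(t)$. We repeat Step 2 for $v=\rho-\tilde\rho$, with $m=7$ and $\eps=0$. For $|\alpha|\le6$ the source term is
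\[
r_\alpha=(\mathcal L_\gamma(\rho)-\mathcal L_\gamma(\tilde\rho))Z^\alpha\tilde\rho+R_{\alpha,\gamma}(\rho)-R_{\alpha,\gamma}(\tilde\rho).
\]
Its $H^1$ norm is at most $C\|v\|_{H^7}$, because $Z^\alpha\tilde\rho$ is bounded in $H^2$. Gronwall's inequality gives $v=0$. \qed

\subsection{Proof of Theorem \ref{thm-burst}}
Let $L_0:=C_S\kappa\big(\beta\lambda_-(1-e_2)\big)^{-1/2}$. We have $L(\Omega_*(t))=(4\pi/63)^{1/6}a_1(t)$. By Lemma \ref{lem-ell} we can thus fix $T$ such that $L(\Omega_*(T))\ge L_0+3$.

By Proposition \ref{prop-limit}, if $\delta_*$ and $\gamma$ are small enough, the classical solution exists on $[0,T]$ and
\[
L(\Omega(T))\ge L_0+2,\qquad|\Gamma(T)|\le|\partial\Omega_*(T)|+1 .
\]
Decreasing $\gamma$ further, we ensure that the number $L_c$ associated with $\Omega(T)$ is at most $L_0+1$. Proposition \ref{prop-escape}, applied from time $T$, shows that $e^{-(t-T)}L(\Omega(t))$ is at least $1$ and has a finite limit. \qed

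\section{Convex steady drops}\label{sec-steady}

In this section $\Omega$ is a convex steady drop, $0<\lambda\le1$, and $\mathcal F=\R^3\setminus\overline\Omega$. Constants depend only on $e_2$. We introduce
\[
X=\int_{\mathcal F}|D(w)|^2,\quad I=\int_\Omega|D(u)|^2,\quad J=\int_\Omega E:D(u),\quad K=|E|^2|\Omega|,\quad Q=-\frac\gamma2\int_\Gamma n\cdot En .
\]
We have $\int_\Omega|D(w)|^2=I-2J+K$ and $\int_\Omega E:D(w)=J-K$. Since $u\cdot n=0$, the identity \eqref{energy} becomes
\begin{equation}\label{steady-energy}
Q=X+\lambda I+K-(1+\lambda)J .
\end{equation}

\subsection{Coercivity of the energy balance}

\begin{lem}\label{lem-convex}
We have
\[
K\le6Q,\qquad\int_{\mathcal F}|\nabla w|^2\le12\,Q,\qquad\int_\Omega|\nabla w|^2\le\frac{CQ}\lambda .
\]
\end{lem}

\begin{proof}
The field $u$ is smooth in $\overline\Omega$, divergence-free and tangent to $\Gamma$. Hence
\[
\int_\Omega\nabla u:\nabla u^T=\int_\Gamma(u\cdot\nabla u)\cdot n=-\int_\Gamma(u\cdot\nabla_\Gamma n)\cdot u\le0,
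\]
where the last inequality is due to convexity. Using \eqref{korn} and $w=u-Ex$, we deduce
\begin{equation}\label{null}
\int_{\mathcal F}\nabla w:\nabla w^T=-\int_\Omega\nabla w:\nabla w^T=-\int_\Omega\nabla u:\nabla u^T+2J-K\ge2J-K .
\end{equation}
Pointwise, $\nabla w:\nabla w^T\le|D(w)|^2$. Thus $J\le\frac12(X+K)$. We also have $J\le\sqrt{IK}\le\frac34I+\frac13K$. In \eqref{steady-energy} we use the first bound for $J$ and the second one for $\lambda J$. This gives
\begin{equation}\label{coercive}
Q\ge\frac X2+\frac{\lambda I}4+\Big(\frac12-\frac\lambda3\Big)K\ge\frac X2+\frac{\lambda I}4+\frac K6 ,
\end{equation}
which contains the first assertion.

Next, \eqref{steady-energy} shows that $J\ge-Q$. From $|\nabla w|^2=2|D(w)|^2-\nabla w:\nabla w^T$, \eqref{null} and \eqref{coercive}, we get
\[
\int_{\mathcal F}|\nabla w|^2\le2X+K-2J\le12\,Q .
\]
Finally, by \eqref{korn}, $\int_{\R^3}|\nabla w|^2\le2(X+2I+2K)\le CQ/\lambda$.
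\end{proof}

\subsection{A trace inequality for thin bodies}

\begin{lem}\label{lem-trace}
For every $w\in\V$,
\[
\int_\Omega|w|^2\le C\Big(b_3^2\int_\Omega|\nabla w|^2+b_1b_3\int_{\mathcal F}|\nabla w|^2\Big).
\]
\end{lem}

\begin{proof}
By density we may assume that $w$ is smooth and compactly supported. Let $x_0$ be the center of $\mathcal E$. Consider a line parallel to the shortest axis of $\mathcal E$ which meets $\Omega$. It does so along an interval $(s_-,s_+)$ of length at most $6b_3$. On this line,
\[
\int_{s_-}^{s_+}|w|^2\le Cb_3^2\int_{s_-}^{s_+}|w'|^2+Cb_3|w(s_+)|^2,\qquad|w(s_+)|^2\le2\int_{s_+}^{s_++b_1}\Big(\frac{|w|^2}{b_1}+b_1|w'|^2\Big).
\]
The last segment lies in $\mathcal F$, within distance $4b_1$ of $x_0$. Integrating over all such lines, we obtain
\[
\int_\Omega|w|^2\le Cb_3^2\int_\Omega|\nabla w|^2+Cb_1b_3\int_{\mathcal F}\Big(\frac{|w|^2}{|x-x_0|^2}+|\nabla w|^2\Big).
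\]
Each ray from $x_0$ meets $\mathcal F$ in a half-line $(r_0,\infty)$. On it,
\[
\int_{r_0}^\infty|w|^2dr\le-2\int_{r_0}^\infty r\,w\cdot\partial_rw\,dr,\qquad\text{hence}\qquad\int_{r_0}^\infty|w|^2dr\le4\int_{r_0}^\infty|\partial_rw|^2r^2dr .
\]
This is Hardy's inequality $\int_{\mathcal F}|w|^2/|x-x_0|^2\le4\int_{\mathcal F}|\nabla w|^2$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-steady}}
\emph{Step 1: The thickness.} John's theorem and $|\Omega|=4\pi/3$ give $\frac1{27}\le b_1b_2b_3\le1$. The area of convex bodies is monotone under inclusion, so $2\pi b_1b_2\le|\Gamma|\le Cb_1b_2$. Consequently
\begin{equation}\label{Qbound}
Q\le C\gamma|\Gamma|\le\frac{C\gamma}{b_3}.
\end{equation}
Since $K\ge2\pi$, Lemma \ref{lem-convex} yields $b_3\le C\gamma$.

\emph{Step 2: The length.} The field $Ex$ is a gradient, and $u$ is divergence-free and tangent to $\Gamma$. Hence $\int_\Omega u\cdot Ex=0$, that is $\int_\Omega|Ex|^2=-\int_\Omega w\cdot Ex$. As $e_2\ne0$, the matrix $E$ is invertible, and we deduce
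\[
\int_\Omega|w|^2\ge\int_\Omega|Ex|^2\ge c\int_{\mathcal E}|x|^2\ge c\,b_1^2 .
\]
Combining this with Lemma \ref{lem-trace}, Lemma \ref{lem-convex} and \eqref{Qbound}, we find
\[
b_1^2\le C\Big(\frac{b_3^2}\lambda+b_1b_3\Big)\frac\gamma{b_3}\le C\Big(\frac{\gamma^2}\lambda+\gamma b_1\Big).
\]
Thus $b_1\le C\gamma\lambda^{-1/2}$. Then $\frac1{27}\le b_1^2b_3\le C\gamma^3/\lambda$, which completes the proof of \eqref{sizes}.

\emph{Step 3: Bodies of revolution.} Let $e_2=-\frac12$ and let $\Omega$ be a body of revolution about the $x_1$-axis. We claim that $b_2\le27\,b_3$. By uniqueness, $\mathcal E$ has the same symmetry as $\Omega$. So either $b_2=b_3$, or $b_1=b_2$ and the shortest axis is the $x_1$-axis.

In the second case we use $-n\cdot En=\frac32(n_2^2+n_3^2)-1$ and $Q>0$. They give
\[
\int_\Gamma(n_2^2+n_3^2)\ge\frac23|\Gamma|\ge\frac{4\pi}3b_1^2 .
\]
On the other hand, for $i=2,3$, the integral $\int_\Gamma|n_i|$ is twice the area of the projection of $\Omega$ along the $x_i$-axis. It is therefore at most $18\pi b_1b_3$. Hence $b_1\le27\,b_3$, and the claim follows.

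Thus $b_2\le C\gamma$, and
\[
\frac1{27}\le b_1b_2b_3\le C\gamma^2b_1\le C\gamma^3\lambda^{-1/2}.
\]
Since $\gamma=1/\Ca$, this is \eqref{taylor}. \qed

\end{document}
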